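\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{kor}[sat]{Corollary}
\newtheorem{prop}[sat]{Proposition}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\theoremstyle{remark}
\newtheorem*{bem}{Remark}
\numberwithin{equation}{section}

\newcommand{\BF}{\mathbb F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CE}{\mathcal E}
\newcommand{\CS}{\mathcal S}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\cd}{cd}

\begin{document}

\title[The dimension of $\Out(G)$]{The cohomological dimension of the outer automorphism group of a hyperbolic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every Gromov-hyperbolic group $G$, possibly with torsion, and every field $\BF$, we determine the top degree in which $\Out(G)$ has non-zero cohomology with coefficients in $\BF[\Out(G)]$. This gives the exact value of the virtual cohomological dimension of $\Out(G)$ whenever it is finite. The answer is a sum of known terms for the one-ended pieces of $G$ and of one explicit term for each conjugacy class of edge groups in a Stallings--Dunwoody splitting. In particular, we obtain the virtual cohomological dimension of the centralizer of every finite subgroup of $\Out(F_n)$.
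\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a Gromov-hyperbolic group. The virtual cohomological dimension of $\Out(G)$ was computed by Culler and Vogtmann for free groups \cite{CV}, and by Harer and Ivanov for surface groups \cite{Harer,Ivanov}. For one-ended $G$, work of Sela and Levitt \cite{Sela,Levitt} reduces the problem to mapping class groups.

Less is known when $G$ has infinitely many ends. For virtually free $G$, Krsti\'c and Vogtmann \cite{KV} constructed a contractible complex whose dimension bounds $\vcd(\Out(G))$ from above. The exact value is known for free products of finite groups and a free group \cite{Collins,KV,MM}. For torsion-free $G$, Guirardel and Levitt \cite{GL} proved that $\vcd(\Out(G))$ is finite. Degrijse and Souto \cite{DS} estimated it for a family of free products, and showed that torsion in the cohomology of the factors can make it unexpectedly small. In the presence of torsion, it is already a non-trivial matter to decide when $\Out(G)$ is finite \cite{Pettet,GLrel}. As far as we know, the exact dimension has not been determined for general virtually free groups, or for general torsion-free hyperbolic groups.

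In this paper we compute it for all hyperbolic groups. To avoid any assumption on torsion, we use the following invariant.

\begin{defi*}
For a group $\Gamma$ of type $\mathrm{FP}_\infty$ and a field $\BF$, set
$$d_\BF(\Gamma)=\sup\{n\mid \mathrm H^n(\Gamma,\BF[\Gamma])\neq0\}.$$
We call a group \emph{tame} if it is of type $\mathrm{FP}_\infty$ and the set on the right is finite and non-empty for every $\BF$.
\end{defi*}

If such a group has finite virtual cohomological dimension, then $\vcd(\Gamma)$ is the maximum of $d_\BF(\Gamma)$ over the prime fields (Lemma \ref{lem-vcd}). By Bestvina and Mess \cite{BM}, a hyperbolic group $H$ is tame and $d_\BF(H)=\dim_\BF\partial H+1$. In particular $d_\BF(H)=0$ exactly when $H$ is finite. We write $z(H)$ for the rank of the centre of $H$, which vanishes unless $H$ is virtually cyclic.

By \cite{Dunwoody}, $G$ acts cocompactly and without inversions on a tree $T$ with finite edge stabilizers, such that every vertex stabilizer is finite or one-ended. We call any such $T$ a \emph{Stallings--Dunwoody tree}. It need not be minimal or reduced.

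Let $K$ be the stabilizer of an edge of $T$, and put $W_K=N_G(K)/K$. In the fixed tree $T^K$, collapse every edge whose $G$-stabilizer is larger than $K$. The result is a $W_K$-tree $T_K$ with trivial edge stabilizers. A vertex of $T_K$ is \emph{marked} if it is the image of a vertex whose $G$-stabilizer is larger than $K$. The graph $W_K\backslash T_K$ is finite. Let $b$ be its first Betti number, and let $A_1,\dots,A_t$ be the groups carried by its marked vertices. Thus
$$W_K=A_1*\dots*A_t*F_b.$$
Some of the $A_i$ may be trivial, and these are counted in $t$. Put $\epsilon=1$ if $b\ge1$, all the $A_i$ are finite and at most one of them is non-trivial. Put $\epsilon=0$ otherwise. Finally, set
\begin{equation}\label{eq-delta}
\delta_\BF(K)=\sum_{i=1}^t d_\BF(A_i)+(t+2b-2)\,d_\BF(W_K)-\epsilon .
\end{equation}
Normalizers of finite subgroups are quasiconvex \cite[III.$\Gamma$.4]{BH}, so $W_K$ and its free factors $A_i$ are hyperbolic and \eqref{eq-delta} makes sense.

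Here is the main result.

\begin{sat}\label{main}
Let $G$ be a hyperbolic group and $T$ a Stallings--Dunwoody tree for $G$. Then $\Out(G)$ is tame, and for every field $\BF$ we have
$$d_\BF(\Out(G))=z(G)+\sum_v d_\BF(\Out(G_v))+\sum_K\delta_\BF(K).$$
Here $v$ runs over the orbits of vertices with one-ended stabilizer, and $K$ over the conjugacy classes of edge stabilizers. The group $\Aut(G)$ is tame too, and its dimension is given by the same formula with $d_\BF(G)$ in place of $z(G)$.
\end{sat}

The terms $d_\BF(\Out(G_v))$ are known and do not depend on $\BF$, see Section \ref{sec-one-end}. We add nothing new about them.

For virtually free groups, all the dimensions in \eqref{eq-delta} are $0$ or $1$ and the formula becomes a count.

\begin{kor}\label{cor-vfree}
Let $G$ be finitely generated and virtually free, but not virtually cyclic. Then
$$\vcd(\Out(G))=\sum_K\,(t+t_\infty+2b-2-\epsilon).$$
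The sum is over the conjugacy classes of edge stabilizers $K$ with infinite normalizer, the numbers $t,b,\epsilon$ are those attached to $K$, and $t_\infty$ is the number of infinite groups among $A_1,\dots,A_t$.

If $Q\subset\Out(F_n)$ is finite and $n\ge2$, then the virtual cohomological dimension of the centralizer of $Q$ is given by this sum, where $G$ is the preimage of $Q$ in $\Aut(F_n)$.
\end{kor}

For torsion-free groups only $K=1$ occurs, but the field matters.

\begin{kor}\label{cor-tf}
Let $G=G_1*\dots*G_p*F_b$, where $p\ge1$ and the $G_i$ are one-ended torsion-free hyperbolic groups. Then
$$\vcd(\Out(G))=\sum_{i}\vcd(\Out(G_i))+\max_\BF\Big(\sum_{i}\cd_\BF(G_i)+(p+2b-2)\max_i\cd_\BF(G_i)\Big),$$
where $\BF$ runs over the prime fields.
\end{kor}

\begin{bem}
One cannot replace $\BF$ by $\BZ$ here. Take $b=0$ and $p\ge2$, and let $\ell_1,\dots,\ell_p$ be distinct primes. By \cite{Dra1} we can choose $G_i$ of dimension $3$ in characteristic $\ell_i$ and of dimension $2$ in every other characteristic. The bracket then equals $5p-5$ in the characteristics $\ell_i$ and $4p-4$ in all others, whereas integral dimensions would give $6p-6$. The number $5p-5$ appears as an upper bound in \cite[Prop.~4.1]{DS}.
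\end{bem}

The proof of Theorem \ref{main} goes by induction on the number of edges of $G\backslash T$. Take an edge stabilizer $K$ of least order, and cut $T$ along the edges whose stabilizers are conjugate to $K$. The stabilizers of the pieces are essentially canonical, so a finite index subgroup of $\Out(G)$ maps to the product of their outer automorphism groups. The main step is to identify the kernel. Up to an abelian normal subgroup, it is the automorphism group of a groupoid, and this group depends only on $N_G(K)$. For this we use the tree of cylinders of Guirardel and Levitt \cite{GLcyl}.

After dividing by $K$ we are left with the free product $W_K$. As in \cite{DS}, we treat it using the spectral sequence for the action on the spine of an outer space, together with a count of valences. We work over a field throughout, because dimensions then add up in extensions. Day, Sale and Wade \cite{DSW} used such additivity to compute the dimension of outer automorphism groups of right angled Artin groups.

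\section{Cohomological preliminaries}\label{sec-tools}

This section collects standard facts about $d_\BF$. From now on $\BF$ is an arbitrary field and we write $d=d_\BF$.

\subsection{Extensions and actions}
By Shapiro's lemma, tameness and the value of $d$ do not change on passing to a subgroup or an overgroup of finite index. The next lemma goes back to Fel'dman \cite{Feldman}.

\begin{lem}\label{lem-ext}
Let $1\to N\to\Gamma\to Q\to1$ be exact.
\begin{itemize}
\item[(a)] If $N$ and $Q$ are tame, then so is $\Gamma$, and $d(\Gamma)=d(N)+d(Q)$.
\item[(b)] If $\Gamma$ is tame and $N$ is virtually $\BZ^r$, then $Q$ is tame and $d(Q)=d(\Gamma)-r$.
\end{itemize}
\end{lem}

\begin{proof}
In both cases all three groups are of type $\mathrm{FP}_\infty$ by \cite[Prop.~2.7]{Bieri}, so their cohomology commutes with direct sums. Decomposing $\Gamma$ into cosets of $N$, we see that $\mathrm H^j(N,\BF[\Gamma])$ is a direct sum of copies of $\mathrm H^j(N,\BF[N])$, permuted simply transitively by $Q$. It is therefore a free $\BF[Q]$-module, and the Lyndon--Hochschild--Serre spectral sequence reads
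$$E_2^{i,j}\cong\mathrm H^i(Q,\BF[Q])\otimes_\BF\mathrm H^j(N,\BF[N])\Longrightarrow\mathrm H^{i+j}(\Gamma,\BF[\Gamma]).$$
In case (a), the term with $(i,j)=(d(Q),d(N))$ is non-zero, and every term with larger $i$ or larger $j$ vanishes. In case (b), only the row $j=r$ is non-zero, and we get $\mathrm H^i(Q,\BF[Q])\cong\mathrm H^{i+r}(\Gamma,\BF[\Gamma])$.
\end{proof}

In particular, a homomorphism with finite kernel and image of finite index affects neither tameness nor $d$.

\begin{lem}\label{lem-action}
Let $\Gamma$ act cocompactly on a contractible simplicial complex. Suppose that the stabilizer $\Gamma_\sigma$ of each simplex $\sigma$ is tame and fixes $\sigma$ pointwise. Put $M=\max_\sigma(\dim\sigma+d(\Gamma_\sigma))$. Then $\Gamma$ is of type $\mathrm{FP}_\infty$ and $\mathrm H^n(\Gamma,\BF[\Gamma])=0$ for $n>M$. If the maximum is attained at a vertex, then $d(\Gamma)=M$.
\end{lem}

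\begin{proof}
The first claim is \cite[Prop.~1.1]{Brown2}. Consider the spectral sequence
$$E_1^{i,j}=\bigoplus_{\sigma}\mathrm H^j(\Gamma_\sigma,\BF[\Gamma])\Longrightarrow\mathrm H^{i+j}(\Gamma,\BF[\Gamma]),$$
where $\sigma$ runs over the orbits of $i$-simplices \cite[VII.7]{Brown}. The summand of $\sigma$ is a non-empty direct sum of copies of $\mathrm H^j(\Gamma_\sigma,\BF[\Gamma_\sigma])$. Hence $E_1^{i,j}=0$ for $i+j>M$.

If the maximum is attained at a vertex, then $E_1^{0,M}\ne0$. No differential arrives at this term, and those leaving it land in total degree $M+1$. So it survives.
\end{proof}

The second statement of the next lemma can be found in \cite{Dra2}.

\begin{lem}\label{lem-vcd}
Let $\Gamma$ be of type $\mathrm{FP}_\infty$, and let $\Gamma_0$ be a finite index subgroup of finite cohomological dimension. Then $\Gamma$ is tame and $d_\BF(\Gamma)=\cd_\BF(\Gamma_0)$. Moreover, $\vcd(\Gamma)$ is the maximum of $d_\BF(\Gamma)$ over the prime fields.
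\end{lem}

\begin{proof}
The group $\Gamma_0$ is of type $\mathrm{FP}$, so its dimension over $\BZ$ or $\BF$ is detected by group ring coefficients \cite[VIII.6.7]{Brown}. Let $n=\cd(\Gamma_0)$ and $D=\mathrm H^n(\Gamma_0,\BZ[\Gamma_0])$. Being non-zero and finitely generated over $\BZ[\Gamma_0]$, the module $D$ has a simple quotient, which is a vector space over some prime field $\BF$. For this field $\mathrm H^n(\Gamma_0,\BF[\Gamma_0])=D\otimes\BF\ne0$.
\end{proof}

\subsection{One-ended groups}\label{sec-one-end}
We quote the following description, due to Sela \cite{Sela} in the torsion-free case.

\begin{sat}[Levitt \cite{Levitt}]\label{th-levitt}
Let $G$ be a one-ended hyperbolic group. A finite index subgroup of $\Out(G)$ maps onto a finite direct product $\prod_j M_j$ with kernel virtually $\BZ^r$. Up to finite kernels and finite index, each $M_j$ is the mapping class group of a surface of finite type.
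\end{sat}

The number $r$ and the surfaces are read off from the JSJ decomposition of $G$. Mapping class groups are virtual duality groups with $\BZ$-free dualizing module, and their dimensions are known \cite{Harer,Ivanov}. By Lemma \ref{lem-ext}, $\Out(G)$ is thus tame, and $d(\Out(G))$ is $r$ plus the sum of these dimensions, whatever the field.

\section{Automorphisms of free products}\label{sec-free}

In this section we introduce the groups whose dimensions are the numbers \eqref{eq-delta}, and compute those dimensions.

\subsection{Groupoids}
Let $H$ be a group and $H_\bullet=(H_1,\dots,H_t)$ a list of subgroups, with $t\ge1$. Denote by $H^{[t]}$ the groupoid with objects $1,\dots,t$ in which the morphisms from $i$ to $i'$ are the elements of $H$, composed by multiplication. We regard $H_i$ as a group of morphisms from $i$ to itself.

Let $\CA(H;H_\bullet)$ be the group of automorphisms of $H^{[t]}$ that fix every object and every element of every $H_i$. Let $\Out(H;H_\bullet)\subset\Out(H)$ consist of the classes of those automorphisms that agree on each $H_i$ with some inner automorphism of $H$.

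An automorphism of $H^{[t]}$ fixing the objects has the form
$$(h\colon i\to i')\longmapsto(c_{i'}\,\varphi(h)\,c_i^{-1}\colon i\to i')$$
with $\varphi\in\Aut(H)$ and $c_1,\dots,c_t\in H$, and it determines the outer class of $\varphi$. It fixes $H_i$ pointwise if and only if $\varphi(h)=c_i^{-1}hc_i$ for all $h\in H_i$. If $\varphi$ is inner we may take it to be the identity, and then the condition says that $c_i$ lies in the centralizer $C_H(H_i)$. This gives an exact sequence
\begin{equation}\label{eq-seq}
1\to Z(H)\to\prod_{i=1}^tC_H(H_i)\to\CA(H;H_\bullet)\to\Out(H;H_\bullet)\to1 .
\end{equation}

Our aim is the following proposition.

\begin{prop}\label{prop-free}
Let $W=A_1*\dots*A_t*F_b$, where $t\ge1$ and the $A_i$ are hyperbolic and possibly trivial. Then $\CA(W;A_\bullet)$ is tame and, with $\epsilon$ as in the introduction,
$$d(\CA(W;A_\bullet))=\sum_{i=1}^td(A_i)+(t+2b-2)\,d(W)-\epsilon.$$
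\end{prop}

\subsection{The spine}
For the moment, let $W=A_1*\dots*A_p*F_b$ with all $A_i$ non-trivial and hyperbolic, $p\ge1$ and $p+b\ge2$. We have
\begin{equation}\label{eq-dW}
d(W)=\max\{1,d(A_1),\dots,d(A_p)\}.
\end{equation}
If some $A_i$ is infinite, this follows from Lemma \ref{lem-action} applied to a Bass--Serre tree. Otherwise $W$ is infinite and virtually free.

Consider the minimal simplicial $W$-trees with trivial edge stabilizers whose non-trivial vertex stabilizers are exactly the conjugates of the $A_i$, and whose other vertices have valence at least $3$. Their equivariant isomorphism classes form a poset under collapse. Let $\CS$ be its geometric realization. The quotient graph of such a tree has first Betti number $b$. It has one vertex for each $A_i$, whose valence we call $n_i$.

We need two results of Guirardel and Levitt.
\begin{itemize}
\item The complex $\CS$ is contractible. See \cite{GL}, and \cite[Th.~6.1]{GLdef} for factors that are infinite cyclic or freely decomposable.
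\item The elements of $\Out(W)$ that fix a tree and act trivially on its quotient graph form the group $\prod_i\big(A_i^{n_i-1}\rtimes\Aut(A_i)\big)$, see \cite[\S5]{GL} and \cite{Levitt}. Those which belong to $\Out(W;A_\bullet)$ form the subgroup
\begin{equation}\label{eq-stab}
\prod_{i=1}^p\big(A_i^{n_i-1}\rtimes\Inn(A_i)\big).
\end{equation}
\end{itemize}
There are finitely many labelled quotient graphs, and two trees with the same labelled quotient graph differ by an element of $\Out(W;A_\bullet)$. Hence this group acts cocompactly on $\CS$.

For $b=0$, the following count is \cite[Lemma 4.1]{DS}.

\begin{lem}\label{lem-count}
Let $\sigma$ be a simplex of $\CS$, and let $n_1,\dots,n_p$ be the valences for the largest tree of $\sigma$. Then
$$\dim\sigma+\sum_{i=1}^p(n_i-1)\le p+2b-2.$$
\end{lem}

\begin{proof}
Suppose that the quotient graph of the largest tree has $u$ vertices with trivial group. Each proper collapse lowers the number of vertices, and at least $p$ vertices always remain. Thus $\dim\sigma\le u$. Summing the valence minus $2$ over all vertices gives $2b-2$, so $u+\sum_i(n_i-2)\le2b-2$.
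\end{proof}

\begin{lem}\label{lem-FR}
The group $\Gamma=\Out(W;A_\bullet)$ is tame, and
$$d(\Gamma)=\sum_{i=1}^p\big(d(A_i)-z(A_i)\big)+(p+2b-2)\,d(W)-\epsilon .$$
\end{lem}

\begin{proof}
Put $c=p+2b-2$ and $a=\sum_i(d(A_i)-z(A_i))$. The stabilizer of a simplex $\sigma$ contains with finite index the group \eqref{eq-stab} of its largest tree. By Lemma \ref{lem-ext} it is tame, and
$$d(\Gamma_\sigma)=a+\sum_i(n_i-1)\,d(A_i).$$
From \eqref{eq-dW} and Lemma \ref{lem-count} we get
$$\dim\sigma+d(\Gamma_\sigma)\le a+c\,d(W).$$

Suppose first that some $A_i$ is infinite. After renumbering, $d(A_1)=d(W)$. Take the graph with $b$ loops at the vertex of $A_1$, and with one edge from there to each of the other $p-1$ vertices. It has $n_1-1=c$ and $n_i=1$ for $i\ge2$. Equality therefore holds at a vertex of $\CS$, and Lemma \ref{lem-action} gives the claim.

Now suppose that all the $A_i$ are finite, so that $a=0$ and $d(W)=1$. This case is known \cite{Collins,KV}, and we include the short argument. The group $\Out(W)$ has finite virtual cohomological dimension by \cite{KV}. By Lemmas \ref{lem-action} and \ref{lem-vcd}, $\Gamma$ is tame, $d(\Gamma)\le c$, and $d(\Gamma)$ is at least the rank of any free abelian subgroup.

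Let $x_1,\dots,x_b$ be a basis of $F_b$. If $p\ge2$, put $P=A_1*A_2$. If $p=1$, put $P=A_1*\langle x_1\rangle$. Choose $w\in P$ of infinite order. Consider the automorphisms that fix $P$ pointwise, conjugate each remaining $A_i$ by a power of $w$, and multiply each remaining $x_j$ on the left and on the right by powers of $w$. They form a free abelian group, of rank $c$ if $p\ge2$ and of rank $c-1$ if $p=1$. It embeds in $\Gamma$, because $P$ has trivial centralizer in $W$. This settles the case $p\ge2$.

It remains to show that $d(\Gamma)\le c-1$ when $p=1$. Only one vertex of the quotient graph then has a non-trivial group, so we stay in the poset if we collapse all edges that project to separating edges. This operation preserves the order and moves each element downwards. Hence $\CS$ deformation retracts onto the invariant subcomplex spanned by the trees whose quotient has no separating edge. For these trees $n_1\ge2$, so the subcomplex has dimension at most $c-1$ by Lemma \ref{lem-count}. All stabilizers are finite, and we conclude with Lemma \ref{lem-action}.
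\end{proof}

\subsection{Proof of Proposition \ref{prop-free}}
Number the factors so that $A_1,\dots,A_p$ are the non-trivial ones. Then $C_W(A_i)=Z(A_i)$ for $i\le p$, and $C_W(A_i)=W$ for $i>p$. Put $\Gamma=\Out(W;A_\bullet)$. If $\Gamma$ is tame, then \eqref{eq-seq} and Lemma \ref{lem-ext} show that $\CA(W;A_\bullet)$ is tame, of dimension
\begin{equation}\label{eq-sum}
\sum_{i=1}^pz(A_i)+(t-p)\,d(W)-z(W)+d(\Gamma).
\end{equation}
There are three cases.
\begin{itemize}
\item If $p\ge1$ and $p+b\ge2$, then $z(W)=0$ and the claim follows from Lemma \ref{lem-FR}.
\item If $p=1$ and $b=0$, then $W=A_1$ and $\Gamma$ is trivial. So \eqref{eq-sum} equals $(t-1)\,d(W)$, as claimed.
\item If $p=0$, then $\Gamma=\Out(F_b)$. By \cite{CV} this group is tame, and
\begin{equation}\label{eq-CV}
d(\Out(F_b))-z(F_b)=\begin{cases}2b-3&\text{if }b\ge1,\\0&\text{if }b=0.\end{cases}
\end{equation}
(For $b\ge2$ the lower bound comes from a free abelian subgroup, so it holds over every field.) Thus \eqref{eq-sum} equals $t+2b-3$ if $b\ge1$ and $0$ if $b=0$, again as claimed.\qed
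\end{itemize}

\subsection{Finite normal subgroups}
We will apply Proposition \ref{prop-free} by way of the following lemma.

\begin{lem}\label{lem-finite}
Let $K$ be a finite normal subgroup of a group $N$, and suppose that $W=N/K=A_1*\dots*A_t*F_b$ with $t\ge1$ and all $A_i$ finitely generated. Let $N_i\subset N$ be the preimage of $A_i$. Then the natural homomorphism $\CA(N;N_\bullet)\to\CA(W;A_\bullet)$ has finite kernel and image of finite index.
\end{lem}

\begin{proof}
The homomorphism exists because elements of $\CA(N;N_\bullet)$ fix the copy of $K$ at each object.

The groupoid $W^{[t]}$ is freely generated by the groups $A_i$ and finitely many arrows, namely a basis of $F_b$ at the object $1$ and the neutral element viewed as an arrow $1\to i$ for each $i\ge2$. Lift these to arrows $e_1,\dots,e_r$ of $N^{[t]}$, and let $\theta_k\in\Aut(K)$ be conjugation by $e_k$. Then $N^{[t]}$ is presented by the groups $N_i$, the arrows $e_k$ and the relations $e_k\kappa e_k^{-1}=\theta_k(\kappa)$ for $\kappa\in K$. Indeed, in the groupoid with this presentation the copies of $K$ form a normal subgroupoid with quotient $W^{[t]}$, so its map to $N^{[t]}$ is bijective.

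An element of the kernel is determined by the images of the $e_k$, and the image of $e_k$ lies in $e_kK$. So the kernel is finite.

Conjugation defines a functor $\omega\colon W^{[t]}\to\Out(K)$. There are only finitely many functors from a finitely generated groupoid to a finite group. Hence the elements $\Theta\in\CA(W;A_\bullet)$ with $\omega\circ\Theta=\omega$ form a subgroup of finite index. For such a $\Theta$, the arrow $\Theta(e_kK)$ has a lift $e_k'$ which acts on $K$ exactly as $\theta_k$. By the presentation, $e_k\mapsto e_k'$ defines an endomorphism of $N^{[t]}$ that fixes the $N_i$ pointwise. It is the identity on $K$ and induces $\Theta$ on the quotient, so it is an automorphism lifting $\Theta$.
\end{proof}

\section{Splittings over finite groups}\label{sec-split}

In this section we prove the results stated in the introduction. Let $G$ be hyperbolic, and let $T$ be a Stallings--Dunwoody tree with at least one edge.

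\subsection{Cutting along a smallest edge group}
Choose an edge stabilizer $K$ of least order, and put $N=N_G(K)$. Let $T'$ be the tree obtained from $T$ by collapsing all edges whose stabilizer is not conjugate to $K$. For a vertex $x$ of $T'$, let $C_x\subset T$ be its preimage. The stabilizer $G_x$ is a vertex group of a splitting over finite groups, so it is hyperbolic. The tree $C_x$ is a Stallings--Dunwoody tree for $G_x$, with fewer orbits of edges than $T$.

Call $x$ \emph{big} if $G_x$ is not conjugate to $K$.

\begin{lem}\label{lem-canonical}
\begin{itemize}
\item[(a)] If $x$ is big, then no stabilizer of a vertex or an edge of $C_x$ is conjugate into $K$. Moreover, $G_x$ is its own normalizer.
\item[(b)] An automorphism of $G$ that preserves the conjugacy class of $K$ permutes the stabilizers of the big vertices.
\end{itemize}
\end{lem}

\begin{proof}
The stabilizer of an edge of $C_x$ has order at least $|K|$ and is not conjugate to $K$, so it is not conjugate into $K$. Suppose that the stabilizer of a vertex $v\in C_x$ is conjugate into $K$. Then no edge of $C_x$ contains $v$, so $C_x=\{v\}$. Since $G_x=G_v$ contains an edge stabilizer, it is conjugate to $K$, and $x$ is not big. In particular, the stabilizer of a big vertex $x$ fixes no edge of $T'$. It thus fixes only $x$, and equals its normalizer. This proves (a).

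Let $\CE$ be the set of finitely generated subgroups of $G$ which have at most one end and are not conjugate into $K$. Consider the equivalence relation on $\CE$ generated by inclusion. A member of $\CE$ fixes a vertex of $T$ but no edge of $T'$. It therefore fixes exactly one vertex of $T'$, which is big. Equivalent members fix the same vertex.

Conversely, a member of $\CE$ fixing $x$ lies in the stabilizer of a vertex of $C_x$. By (a), all vertex and edge stabilizers of $C_x$ belong to $\CE$, and they are equivalent because $C_x$ is connected. So the big vertices correspond equivariantly to the equivalence classes in $\CE$. An automorphism as in (b) preserves $\CE$ and the relation, and (b) follows.
\end{proof}

Assume now that big vertices exist, and let $x_1,\dots,x_m$ represent their orbits. Write $G_j=G_{x_j}$ and $G_\bullet=(G_1,\dots,G_m)$.

\begin{lem}\label{lem-restrict}
There is a homomorphism from a finite index subgroup of $\Out(G)$ to $\prod_j\Out(G_j)$ with kernel $\Out(G;G_\bullet)$ and image of finite index.
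\end{lem}

\begin{proof}
A hyperbolic group has finitely many conjugacy classes of finite subgroups. By Lemma \ref{lem-canonical} (b), the outer automorphisms that preserve the conjugacy classes of $K,G_1,\dots,G_m$ therefore form a subgroup of finite index. It contains $\Out(G;G_\bullet)$, because $K$ is conjugate into $G_1$. As $G_j$ is its own normalizer, restriction defines a homomorphism from this subgroup to $\prod_j\Out(G_j)$. Its kernel is $\Out(G;G_\bullet)$.

Up to conjugation there are only finitely many homomorphisms $K\to G_j$. Hence a finite index subgroup of $\Aut(G_j)$ consists of automorphisms which, on the stabilizer of each edge of $T'$ at $x_j$, agree with an inner automorphism of $G_j$. Such an automorphism extends to an automorphism of $G$ that is a conjugation on every other vertex group of $G\backslash T'$, see \cite[\S2]{Levitt}. So the image has finite index.
\end{proof}

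\subsection{Passing to the normalizer}
The fixed tree $(T')^K$ is obtained from $T^K$ by collapsing the edges with stabilizer larger than $K$. In other words, it is the tree $T_K$ of the introduction. By Lemma \ref{lem-canonical} (a), its marked vertices are exactly its big vertices.

Lift a maximal subtree of $W_K\backslash T_K$ to $T_K$, and let $s_1,\dots,s_t$ be the marked vertices of the lift. Note that $t\ge1$. Put $N_i=N\cap G_{s_i}$ and $A_i=N_i/K$, so that $W_K=A_1*\dots*A_t*F_b$.

\begin{prop}\label{prop-normalizer}
The groups $\CA(G;G_\bullet)$ and $\CA(N;N_\bullet)$ are isomorphic. In particular, $\CA(G;G_\bullet)$ is tame and $d(\CA(G;G_\bullet))=\delta_\BF(K)$.
\end{prop}

\begin{proof}
Every edge of $T'$ is fixed by exactly one conjugate of $K$. So the fixed trees of the conjugates of $K$ cover $T'$, and two of them meet in at most one vertex, which is then big. Replace each of these fixed trees by the cone on its set of big vertices. The result is again a $G$-tree, a version of the tree of cylinders of \cite{GLcyl}. Its quotient graph of groups is bipartite. It has one vertex with group $N$, it has $m$ vertices with groups $G_1,\dots,G_m$, and it has $t$ edges with groups $N_1,\dots,N_t$.

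Write $s_i=g_ix_{j(i)}$ with $g_i\in G$. Define a faithful functor $\iota\colon N^{[t]}\to G^{[m]}$ by sending the object $i$ to $j(i)$, and the morphism $n\colon i\to i'$ to $g_{i'}^{-1}ng_i$. It takes $N_i$ into $G_{j(i)}$, so we have a commutative square of groupoids
$$\begin{array}{ccc}
\bigsqcup_iN_i&\longrightarrow&N^{[t]}\\[2pt]
\big\downarrow&&\big\downarrow{\scriptstyle\iota}\\[2pt]
\bigsqcup_jG_j&\longrightarrow&G^{[m]}.
\end{array}$$
The upper arrow is bijective on objects. The pushout is therefore a connected groupoid with objects $1,\dots,m$, whose vertex group is the fundamental group of the graph of groups above. By Bass--Serre theory, this group maps isomorphically to $G$. Hence the square is a pushout.

Put $K_i=g_i^{-1}Kg_i\subset G_{j(i)}$. The functor $\iota$ identifies the morphisms $i\to i'$ with those morphisms $g\colon j(i)\to j(i')$ which satisfy $gK_ig^{-1}=K_{i'}$. An element $\Phi\in\CA(G;G_\bullet)$ fixes $K_i$ and $K_{i'}$ pointwise, so it permutes this set of morphisms. Consequently there is a unique $\Psi\in\CA(N;N_\bullet)$ with $\iota\circ\Psi=\Phi\circ\iota$.

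Conversely, let $\Psi\in\CA(N;N_\bullet)$. By the pushout property there is a unique endomorphism $\Phi$ of $G^{[m]}$ which fixes the $G_j$ pointwise and satisfies $\Phi\circ\iota=\iota\circ\Psi$. The endomorphism obtained in the same way from $\Psi^{-1}$ is its inverse. Thus $\Phi\mapsto\Psi$ is an isomorphism.

The last assertion follows from Lemma \ref{lem-finite} and Proposition \ref{prop-free}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
For a hyperbolic group $H$ with tame outer automorphism group, put $o(H)=d(\Out(H))-z(H)$. We show by induction on the number of edges of $G\backslash T$ that $\Out(G)$ is tame and that
\begin{equation}\label{eq-goal}
o(G)=\sum_vd(\Out(G_v))+\sum_K\delta_\BF(K).
\end{equation}
If $T$ is a point, then $G$ is finite or one-ended and $z(G)=0$. Tameness was explained in Section \ref{sec-one-end}, and \eqref{eq-goal} is a tautology. Otherwise, choose $K$ and $T'$ as above.

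Suppose that there is no big vertex. Then $T=T'$, and every vertex and edge has stabilizer $K$. So $K$ is the unique maximal finite subgroup of $G$, we have $G/K=F_b$, and there are no marked vertices. Apply Lemma \ref{lem-finite} to $G$, with a list consisting of one trivial subgroup of $F_b$. Since the automorphisms fixing $K$ pointwise have finite index in $\Aut(G)$, we find that $\Aut(G)\to\Aut(F_b)$ has finite kernel and image of finite index. As $\Inn(G)$ maps onto $\Inn(F_b)$, the same holds for $\Out(G)\to\Out(F_b)$. Also $z(G)=z(F_b)$. Thus $\Out(G)$ is tame and $o(G)$ is the number in \eqref{eq-CV}, which is $\delta_\BF(K)$.

Suppose now that there are big vertices. By Lemma \ref{lem-canonical} (a) we have $C_G(G_j)=Z(G_j)$. So \eqref{eq-seq} exhibits $\Out(G;G_\bullet)$ as the quotient of $\CA(G;G_\bullet)$ by a finitely generated abelian group of rank $\sum_jz(G_j)-z(G)$. By Proposition \ref{prop-normalizer} and Lemma \ref{lem-ext} (b), the group $\Out(G;G_\bullet)$ is tame and
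$$d(\Out(G;G_\bullet))=\delta_\BF(K)-\sum_jz(G_j)+z(G).$$
The groups $\Out(G_j)$ are tame by induction. Lemma \ref{lem-restrict} and Lemma \ref{lem-ext} (a) now show that $\Out(G)$ is tame, with
\begin{equation}\label{eq-step}
o(G)=\delta_\BF(K)+\sum_{j=1}^mo(G_j).
\end{equation}

It remains to compare the terms of \eqref{eq-goal} for $T$ with those for the trees $C_{x_j}$. Each $G$-orbit of vertices with one-ended stabilizer meets exactly one $C_{x_j}$, and meets it in a single $G_j$-orbit.

Next, let $K'$ be an edge stabilizer which is not conjugate to $K$. It fixes exactly one vertex $x$ of $T'$, and $x$ is big. Hence $T^{K'}\subset C_x$, and any element of $G$ conjugating $K'$ into $G_x$ belongs to $G_x$. In particular $N_G(K')=N_{G_x}(K')$. It follows that $\delta_\BF(K')$ is the same for $(G,T)$ and for $(G_x,C_x)$. It also follows that the $G$-conjugacy classes of such groups $K'$ correspond bijectively to the $G_j$-conjugacy classes of edge stabilizers of $C_{x_j}$, for $j=1,\dots,m$.

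Substituting the induction hypothesis into \eqref{eq-step} therefore gives \eqref{eq-goal}.

Finally, the statement about $\Aut(G)$ follows from Lemma \ref{lem-ext} and the exact sequence $1\to G/Z(G)\to\Aut(G)\to\Out(G)\to1$.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-vfree}]
The group $\Out(G)$ has finite virtual cohomological dimension by \cite{KV}, so Lemma \ref{lem-vcd} applies. We have $z(G)=0$, and there are no one-ended vertex stabilizers. The groups $W_K$ and $A_i$ are virtually free, so over every field their dimension is $1$ if they are infinite and $0$ otherwise. If $W_K$ is finite, then $b=0$ and $\delta_\BF(K)=0$. The formula now follows from Theorem \ref{main}.

Let $Q\subset\Out(F_n)$ be finite, with preimage $G\subset\Aut(F_n)$. The centralizer of $F_n$ in $\Aut(F_n)$ is trivial. Restriction to $F_n$ therefore identifies the automorphisms of $G$ that preserve $F_n$ with the normalizer of $G$ in $\Aut(F_n)$. These automorphisms have finite index in $\Aut(G)$, since $G$ has finitely many subgroups of index $|Q|$. Dividing by $G$, we see that $N_{\Out(F_n)}(Q)/Q$ has finite index in $\Out(G)$. The centralizer of $Q$ has finite index in the normalizer and $\Out(F_n)$ is virtually torsion-free, so the claim follows.
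\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-tf}]
The groups $\Out(G)$ and $\Out(G_i)$ have finite virtual cohomological dimension by \cite{GL}. By Section \ref{sec-one-end} and Lemma \ref{lem-vcd}, we have $d_\BF(\Out(G_i))=\vcd(\Out(G_i))$ for every $\BF$.

If $p=1$ and $b=0$, there is nothing to prove. Otherwise, let $T$ be the Bass--Serre tree of the free product. Its only edge stabilizer is $K=1$, for which $W_K=G$, $t=p$, $A_i=G_i$ and $\epsilon=0$. By \eqref{eq-dW} we have $d_\BF(G)=\max_i\cd_\BF(G_i)$. Now apply Theorem \ref{main}, and take the maximum over the prime fields as in Lemma \ref{lem-vcd}.
\end{proof}

\end{document}
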